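\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\mZ}{\mathsf{Z}}
\newcommand{\mT}{\mathsf{T}}
\newcommand{\mS}{\mathsf{S}}
\newcommand{\ts}{\tilde\sigma}

\title{Legendrian and transverse isotopy are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two lower bounds for the problem of comparing Legendrian or transverse links. First, there is a universally tight contact homology sphere in which no algorithm decides whether two Legendrian knots, or two transverse knots, are isotopic. Second, in the standard contact $3$-sphere, where Dynnikov--Prasolov have given an algorithm, isotopy of Legendrian links and isotopy of transverse links are PSPACE-hard.
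\end{abstract}

\maketitle

\section{Introduction}
We consider two basic questions about links in contact $3$-manifolds.
\begin{itemize}
\item Is Legendrian (or transverse) isotopy decidable in every closed contact $3$-manifold?
\item How hard is it to decide in the standard contact $3$-sphere?
\end{itemize}
To make them precise, fix a contact surgery diagram of the manifold~\cite{DG04}. A Legendrian link is given by a front in this diagram, and a transverse link is given as the positive push-off of a Legendrian link. Links are oriented and their components are numbered.

In $(S^3,\xi_{st})$, both isotopy problems are decidable by work of Dynnikov--Prasolov~\cite{DP}. Their combinatorial convex surface theory also underlies the algorithm of Kegel--Ren~\cite{KR} for strong quasipositivity. We show that no such algorithm for isotopy exists in general, and that the problem in $S^3$ is PSPACE-hard.

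\subsection{Undecidability in a closed contact manifold}

\begin{Thm}\label{thm:main}
There is a universally tight contact structure on an integer homology $3$-sphere for which Legendrian isotopy of knots and transverse isotopy of knots are both undecidable.

More precisely, let $\Pi$ be a finitely presented group. There are a universally tight contact homology sphere $(M,\xi)$ and an algorithm assigning to each word $w$ in the generators of $\Pi$ a Legendrian knot $L_w\subset M$, such that the following are equivalent:
\begin{enumerate}[(a)]
\item $w=w'$ in $\Pi$;
\item $L_w$ and $L_{w'}$ are Legendrian isotopic;
\item the push-offs of $L_w$ and $L_{w'}$ are transversely isotopic.
\end{enumerate}
\end{Thm}

The knots $L_w$ are images of one knot under contactomorphisms that are smoothly isotopic to the identity. Thus they have the same knot type and the same classical invariants. Legendrian knots that are related by a contactomorphism but are not isotopic were found earlier by Ding--Geiges~\cite{DG10} and Vogel~\cite{Vogel}.

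By a \emph{computable invariant} we mean a computable function from fronts to $\mathbb N$ that is constant on isotopy classes. Theorem~\ref{thm:main} rules out a complete computable invariant. In fact, a single pair of knots defeats all computable invariants at once.

\begin{Cor}\label{cor:invariants}
In some universally tight contact homology sphere there are two non-isotopic Legendrian knots on which all computable invariants agree. The same holds for transverse knots.
\end{Cor}

We derive Theorem~\ref{thm:main} from two propositions. The first treats a handlebody. Honda~\cite{Hon02} classifies tight contact structures on a handlebody by moving bypasses across a system of disks. We arrange for these moves to follow the rules of the constraint logic of Hearn--Demaine~\cite{HD}, and we read off the position of one bypass with a knot.

\begin{Prop}\label{prop:handlebody}
Let $\Pi$ be a finitely presented group. There are a tight contact structure with convex boundary on a handlebody $H$, a Legendrian knot $L\subset H$, and contactomorphisms $\phi_s$ supported in the interior of $H$, one for each generator $s$, with the following properties. Write $\phi_w$ for the composition given by a word $w$.
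\begin{enumerate}[(a)]
\item If $w=1$ in $\Pi$, then $\phi_w(L)$ is Legendrian isotopic to $L$.
\item If the push-offs of $\phi_w(L)$ and $L$ are transversely isotopic in $H$, then $w=1$ in $\Pi$.
\end{enumerate}
\end{Prop}

This handlebody embeds in $(S^3,\xi_{st})$, where all the knots $\phi_w(L)$ become isotopic. The second proposition gives an embedding that creates no new isotopies. Its proof uses covering spaces, in the spirit of the gluing theorems of Colin~\cite{Col99} and Honda--Kazez--Mati\'c~\cite{HKM02}.

\begin{Prop}\label{prop:closed}
The handlebody $H$ constructed for Proposition~\ref{prop:handlebody} has a contact embedding in a universally tight homology sphere $M$ with the following property. If two transverse knots in $H$, both homotopic to $L$, are transversely isotopic in $M$, then they are transversely isotopic in $H$.
\end{Prop}

\subsection{Hardness in the 3-sphere}
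The same handlebodies give a lower bound in the case where an algorithm exists.

\begin{Thm}\label{thm:pspace}
Deciding whether two Legendrian links in $(S^3,\xi_{st})$ are Legendrian isotopic is PSPACE-hard. The same is true for transverse isotopy of transverse links.
\end{Thm}

In particular, unless $\mathrm{NP}=\mathrm{PSPACE}$, the number of Legendrian Reidemeister moves needed to relate two fronts of the same link has no polynomial bound.

\begin{Rmk}
The manifolds in Theorem~\ref{thm:main} are toroidal, and the links in Theorem~\ref{thm:pspace} have many components. Our arguments leave open whether $M$ can be hyperbolic, and whether Theorem~\ref{thm:pspace} holds for knots.
\end{Rmk}

\section{Undecidability in a closed contact manifold}

We use convex surface theory as in~\cite{Gir91,Hon00,Hon02}. Call a convex disk with Legendrian boundary \emph{thin} if its dividing set is a single arc. A \emph{contact handlebody} is a union of tight balls glued along thin disks, or equivalently a standard neighborhood of a Legendrian graph. We need the following standard facts.
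\begin{enumerate}[(F1)]
\item A tight ball with convex boundary has connected dividing set. A contact handlebody is universally tight, it is the only tight structure with its boundary data, and its contactomorphisms rel boundary are contact isotopic to the identity~\cite{Eli92,Col97,Hon02}.
\item If removing a bypass from a tight ball along a given arc would leave the dividing set connected, then such a bypass exists~\cite{Hon02}.
\item In a tight manifold, two isotopic systems of convex disks with the same Legendrian boundary are related by isotopies through convex systems and by pushing one disk across a bypass that misses the others~\cite{Col97,Hon02}.
\end{enumerate}

A \emph{constraint graph} is a finite connected graph without loops, with vertices of three kinds. Each edge carries a \emph{token}. A \emph{state} specifies, for each edge, which of its two ends holds the token. A state is \emph{legal} if it obeys the following rules.
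\begin{itemize}
\item An \emph{OR vertex} has degree at least $2$. It must hold at least one token.
\item An \emph{AND vertex} has one \emph{main} edge and at least one \emph{side} edge. It must hold its main token or all of its side tokens.
\item A \emph{sensor} has degree $1$ and obeys no rule. It is \emph{on} if it holds its token. We require that it is joined by a side edge to an AND vertex of degree $3$ that is adjacent to no other sensor.
\end{itemize}
The OR and AND vertices of degree $3$ are those of~\cite{HD}. Receiving a token never violates the rule at the receiving vertex. States are the vertices of a cube with one coordinate for each edge. Let $X$ be the union of the faces of this cube all of whose vertices are legal.

We now build a handlebody from a constraint graph. Six points on the boundary of a disk have five non-crossing matchings, three of which consist of parallel arcs. A bypass across three parallel arcs rotates the matching by one step, and any other bypass on such a disk is trivial or creates a closed curve (see~\cite{Hon02,Mat}). Draw three of the points on the left and three on the right, and let $\mT$ be the matching that joins left to right. Name the other two parallel matchings so that removing a bypass from a ball acts on a disk in its boundary by
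\begin{equation}\label{eq:cycle}
\mZ\longrightarrow\mT\longrightarrow\mS\longrightarrow\mZ .
\end{equation}
Each of $\mZ$ and $\mS$ has one arc going across and one returning arc on each side. Placed side by side, they satisfy $\mZ\mZ=\mZ$ and $\mS\mS=\mS$, while $\mZ\mS$ and $\mS\mZ$ contain a closed curve.

For a vertex of degree $k$, take a ball with $k$ disks, called \emph{ports}, arranged in a ring on its boundary. Join each port to the next by three parallel dividing arcs. Fill each port with one of $\mZ,\mT,\mS$; matchings are always read after rounding the corners of the ball. The resulting dividing set is connected if and only if
\begin{equation}\label{eq:connected}
\text{at least one of the letters $\mZ,\mS$ occurs, and they do not both occur.}
\end{equation}
A state determines the matchings as follows.
\[
\begin{array}{l|cc}
\text{port}&\text{token held}&\text{token not held}\\\hline
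\text{of an OR vertex}&\mZ&\mT\\
\text{side port of an AND vertex}&\mT&\mS\\
\text{main port of an AND vertex, or port of a sensor}&\mS&\mZ
\end{array}
\]
Comparing with \eqref{eq:cycle} and \eqref{eq:connected}, we see three things.
\begin{enumerate}[(i)]
\item The dividing set is connected exactly when the rule of the vertex holds.
\item Giving up a token is the removal of a bypass.
\item In a legal state, applying \eqref{eq:cycle} at a port whose token is not held disconnects the dividing set.
\end{enumerate}
For each edge, glue the two ports so that ``held'' on one side is identified with ``not held'' on the other. Signs can be matched by a rotation through $\pi$. Removing a bypass from one ball attaches it to the other, so the same gluing works for both positions of the token.

Finally, we attach a contact $1$-handle to each sensor ball. Let $V$ be a standard neighborhood of a Legendrian knot and $V'\subset V$ a standard neighborhood of its positive stabilization. Then $V'$ is obtained from $V$ by removing a bypass~\cite{EH}, whose attaching arc misses a thin meridian disk. Cutting along that disk gives a ball with one port, whose dividing set is connected before and after the removal. This is the sensor ball, and we attach the handle that undoes the cut. Thus a sensor is a copy of $V$ when it is on, and of $V'$ when it is off.

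We obtain a handlebody $H$, a dividing set $\Gamma\subset\partial H$ independent of the state, and for each legal state $\sigma$ a contact structure $\xi_\sigma$ that is tight on each ball.

\begin{Lem}\label{lem:cap}
Let $D\subset H$ be the disk of an edge, and let $a$ be a component of $\partial D\setminus\Gamma$. There is a disk $A$ with a dividing set, attached to $D$ along $\partial D\setminus a$, such that $D\cup A$ is thin for both positions of the token. If we extend an invariant collar $D\times I$ to $(D\cup A)\times I$, then each ball adjacent to $D\cup A$ is contactomorphic, rel its other ports, to the original ball holding the token. In particular, it is tight.
\end{Lem}

\begin{proof}
Two distinct parallel matchings glue to a single circle. Put on $A$ the parallel matching that occurs on $D$ for neither position of the token, opened up at its endpoint in $a$. Then $D\cup A$ is thin in both cases.

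For the rest we use the following observation.
\begin{enumerate}
\item[$(\dagger)$] Let a tight ball $U$ be glued to a port $D$. Suppose that the dividing arcs of $\partial U\setminus D$ close up to a connected curve for both positions of the token. Then gluing $U$ has the same effect as giving the token to the ball with that port.
\end{enumerate}
Indeed, only one of the five matchings has this property. It is realized by a collar of $D$ if the token is held, and by the bypass layer that returns the token otherwise. So $(\dagger)$ follows from (F1).

Apply $(\dagger)$ to $U=(D\times[0,2])\cup(A\times[1,2])$, glued along $D\times\{0\}$. This ball lies in an invariant neighborhood of a thin disk, so it is tight for both positions of the token. Its dividing arcs outside $D\times\{0\}$ do not depend on that position.
\end{proof}

Applying Lemma~\ref{lem:cap} to all edges embeds $(H,\xi_\sigma)$ as a deformation retract of a contact handlebody $H^+$, and the contact structure on $H^+\setminus H$ does not depend on $\sigma$. Hence $\xi_\sigma$ is universally tight and embeds in $(S^3,\xi_{st})$. We use such an embedding to define self-linking numbers in $H$.

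Fix narrow open annuli in $\partial H$ around the boundaries of the disks of the edges, foliated by Legendrian ruling curves. A \emph{disk system} is a union of disjoint properly embedded disks, one bounded by a ruling curve in each annulus. Two convex disk systems are \emph{equivalent} if they are isotopic through convex disk systems.

\begin{Lem}\label{lem:states}
Consider $(H,\xi_{\sigma_0})$, where $\sigma_0$ is legal.
\begin{enumerate}[(a)]
\item The dividing set of any convex disk system $\cD$ is that of a legal state $\sigma(\cD)$. Any two convex disk systems are related by equivalences and by bypass moves that follow edges of $X$.
\item Each edge of $X$ starting at $\sigma(\cD)$ is realized by a bypass move of $\cD$, and the result is unique up to equivalence.
\item For each sensor there is an integer $m$ with the following property. The largest self-linking number of a transverse core of the solid torus cut off by $\cD$ is $m$ if the sensor is on in $\sigma(\cD)$, and $m-2$ if it is off.
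\end{enumerate}
\end{Lem}

\begin{proof}
For (a), by (F3) it suffices to examine one nontrivial bypass inside one piece of $H\setminus\cD$. It applies \eqref{eq:cycle} to a port. What remains of the piece is tight, so \eqref{eq:connected} still holds. (For a sensor, first cut along a convex meridian disk, which is necessarily thin.) By (i)--(iii), the piece held the token and the new state is legal.

The existence in (b) is (F2). Two realizations of the same move cut the piece into a tight ball and a contact handlebody with the same boundary data. By (F1), after adjusting characteristic foliations, they differ by a contact isotopy.

In (c), the solid torus is a standard neighborhood of a Legendrian core, which is unique up to isotopy. The push-off of this core has the largest self-linking number among transverse cores. To see this, identify the solid torus with a neighborhood of the unknot with $tb=-1$ and apply Bennequin's inequality~\cite{Ben}. Under the steps in (a), the Legendrian core changes by an isotopy, except that it is positively stabilized or destabilized when the sensor is switched off or on.
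\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:handlebody}]\hfill

\textbf{Claim 1}: There is a constraint graph with one sensor such that $X$ is connected, $\pi_1(X)\cong\Pi$, and the subcomplex $X_{on}$ where the sensor is on is nonempty and null-homotopic in $X$.

Choose a finite connected flag simplicial complex $P$ with $\pi_1(P)\cong\Pi$, in which no vertex is adjacent to all the others. Take one OR vertex $O$ and an AND vertex $B_v$ for each vertex $v$ of $P$. Join $B_v$ to $O$ by its main edge. Join $B_v$ to $B_{v'}$ by a side edge whenever $v\ne v'$ are not adjacent. For one vertex $v_0$, subdivide the edge from $B_{v_0}$ to $O$ by an AND vertex $B_*$, whose main edge goes to $B_{v_0}$, and attach the sensor to $B_*$.

Call $v$ \emph{active} if $O$ holds the token of the corresponding edge. If $v$ is active, then $B_v$ lacks its main token and so holds all its side tokens. Hence the sets of active vertices in legal states are exactly the nonempty simplices of $P$. Let $X_v\subset X$ be the subcomplex where $v$ is active. These subcomplexes cover $X$, since a cube contained in none of them has a vertex where nothing is active.

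For a simplex $\tau$, the intersection $\bigcap_{v\in\tau}X_v$ is contractible. First move the tokens of all $v\notin\tau$ away from $O$. Next switch the sensor off. Finally, if $v_0\notin\tau$, move the main token of $B_*$ to $B_{v_0}$. Each step preserves legality, so it is a deformation retraction. What remains is a cube, whose coordinates are the side edges between vertices outside $\tau$. By the nerve theorem, $X\simeq P$.

The sensor can be switched on whenever $v_0$ is active. Conversely, in $X_{on}$ the vertex $B_*$ holds its main token, so we can make $v_0$ active. This deforms $X_{on}$ into the contractible complex $X_{v_0}$ and proves the claim.\smallskip

Fix a state $\sigma_0\in X_{on}$. Give $H$ the structure $\xi_{\sigma_0}$, let $\cD_0$ be the original disk system, and let $L$ be the Legendrian core of its sensor.

Suppose that several convex disk systems are pairwise disjoint. Choosing the disk of each edge from any one of them gives another convex disk system. By Lemma~\ref{lem:states}(a), their states therefore lie in a common cube of $X$. Call a lift of $\sigma$ to the universal cover $\widetilde X$, defined on some set of convex disk systems, \emph{coherent} if it sends any two disjoint systems to the ends of a lift of the straight segment between their states.

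\textbf{Claim 2}: There is a coherent lift $\ts$ defined on all convex disk systems.

The space $\mathcal E$ of all smooth disk systems is contractible by Hatcher's theorems~\cite{Hat76,Hat83}. For $\cF\in\mathcal E$, let $\mathcal N(\cF)$ be the set of convex systems disjoint from $\cF$. Any finitely many members of $\mathcal N(\cF)$ are disjoint from a further member, obtained by pushing $\cF$ slightly off itself and making it convex. So the simplicial complex of pairwise disjoint members is contractible. It maps to $X$ by extending $\sigma$ linearly. Hence coherent lifts on $\mathcal N(\cF)$ exist, and each is determined by its value on one member.

These lifts form the fibers of a covering space of $\mathcal E$. Over the open set of systems disjoint from a given convex $\cD$, it is trivialized by the value at $\cD$. The transition functions are locally constant because disjointness is an open condition. Choose a section $\cF\mapsto\lambda_\cF$.

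The value $\lambda_\cF(\cD)$ is the same for all $\cF$ disjoint from $\cD$. Indeed, $\cF$ can be moved arbitrarily close to $\cD$ while staying disjoint from it. Fix a convex $\cD'$ disjoint from $\cD$. For $\cF$ near $\cD$, the value $\lambda_\cF(\cD')$ is constant, and it determines $\lambda_\cF(\cD)$. Setting $\ts(\cD)=\lambda_\cF(\cD)$ proves the claim.\smallskip

\textbf{Claim 3}: Two convex disk systems are equivalent if and only if $\ts$ takes the same value on them.

Nearby systems with the same state are disjoint from a common convex system, so $\ts$ is constant along an equivalence. Conversely, suppose that the values agree. Then the moves of Lemma~\ref{lem:states}(a) follow a null-homotopic edge loop in $X$. By Lemma~\ref{lem:states}(b), edge paths lift uniquely to equivalence classes, so it suffices to see that the boundary of each square of $X$ lifts to a closed path. This holds because the two bypasses at a corner of the square can be chosen disjoint. That is clear if they lie in different pieces. If they lie in the same piece, remove one of them and find the other in what remains. This proves the claim.\smallskip

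Let $\phi$ be a contactomorphism supported in the interior of $H$. Then $\ts\circ\phi$ is also coherent, so $\ts\circ\phi=h(\phi)\ts$ for a unique deck transformation $h(\phi)\in\Pi$. The map $h$ is a homomorphism. It is onto: following an edge loop leads from $\cD_0$ to a system with state $\sigma_0$, and by (F1) this is, up to equivalence, the image of $\cD_0$ under a contactomorphism. Choose $\phi_s$ with $h(\phi_s)=s$.

If $w=1$, then $\phi_w(\cD_0)$ is equivalent to $\cD_0$ by Claim 3. The Legendrian cores $\phi_w(L)$ and $L$ of their sensors are therefore isotopic. This proves (a).

For (b), let $T$ be the push-off of $L$. Extend a transverse isotopy from $\phi_w(T)$ to $T$ to a contact isotopy supported in the interior of $H$. It takes $\phi_w(\cD_0)$ to a system $\cD_1$ disjoint from $T$, with $\ts(\cD_1)=w\,\ts(\cD_0)$. Since $H\setminus T$ is irreducible, $\cD_0$ and $\cD_1$ are isotopic in $H\setminus T$. Approximate such an isotopy by a finite sequence of convex systems in $H\setminus T$ in which consecutive systems are disjoint. For each of them, $T$ is a core of the sensor, so the sensor is on by Lemma~\ref{lem:states}(c). Thus $w$ is represented by a loop in $X_{on}$, and $w=1$ by Claim 1.
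\end{proof}

Now let $H\subset(S^3,\xi_{st})$ come from any constraint graph and legal state. A connected Legendrian graph $G\subset S^3\setminus\operatorname{int}H$ is a \emph{fence} if it cuts $\partial H$ into thin disks, and the part of $S^3\setminus H$ outside a standard neighborhood of $G$ is a union of contact handlebodies. For example, the $1$-skeleton of a contact cell decomposition of $S^3\setminus\operatorname{int}H$ is a fence; see~\cite{Gir02,HKM09}. Let $B$ be the boundary of the ribbon of $G$. It is a strongly quasipositive transverse link~\cite{BI}. We shrink $H$ along an invariant collar so that it misses the neighborhood of $G$.

\begin{Lem}\label{lem:cover}
The handlebody $H$ is $\pi_1$-injective in $W=S^3\setminus B$. Let $\widehat W\supset H$ be the cover with fundamental group $\pi_1(H)$. For all compact sets $C\subset\widehat W$ and $C_0\subset\operatorname{int}H$, there is a contact embedding of a neighborhood of $C\cup C_0$ into $H$ that is the identity on $C_0$.
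\end{Lem}

\begin{proof}
\textbf{Step 1}: The exterior $E$ of $G$.

The manifold $E$ is obtained from $H$ and some tight balls by gluing along thin disks. Cut each sensor along its thin meridian disk, and merge the sensor ball with the adjacent AND ball. By $(\dagger)$, this fills a side port with $\mT$ and leaves a ring of two ports. Now $E$ is a union of balls glued along ports and thin disks, and each ball has either no ports or a ring of at least two.

Let $R_\pm$ be the positive and negative parts of $\partial E$. A \emph{region} is a component of the part of $R_\pm$ on one ball. In a ring, the regions are the rectangles between consecutive ports and the two sides of the ring. So every region is a disk that meets each port or thin disk on the boundary of its ball in at most one arc. In other words, the graph dual to the decomposition of $R_\pm$ into regions is \emph{immersed} in the graph dual to the decomposition of $E$ into balls. It follows that $R_\pm$ is $\pi_1$-injective in $E$. Hence $E$ and $H$ are $\pi_1$-injective in $W$.

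\textbf{Step 2}: The cover as a tree of pieces.

The image of $C$ lies in the interior of the exterior $N$ of a small neighborhood of $B$. We may take $\partial N$ convex and perturb the ribbon to a convex surface $S\subset N$ with Legendrian boundary whose dividing arcs are boundary-parallel, with as many arcs as we like on each boundary component; see~\cite{HKM02,EV}. Removing an invariant neighborhood of $S$ from $N$ leaves a copy of $E$. The two sides of $S$ are $R_\pm$, up to the half-disks cut off by the dividing arcs. We arrange that such a half-disk lies between any two consecutive ports or thin disks along $\partial S$.

The cover of $N$ is a union of covers $Y$ of $E$, joined by invariant collars of covers of $S$. Its fundamental group is carried by the \emph{root} piece, which contains $H$. So the pieces form a tree, and every other piece $Y$ is attached to its parent along a surface $Q$ with $\pi_1(Q)=\pi_1(Y)$. An immersion of connected graphs that is an isomorphism on $\pi_1$ is an embedding. By Step 1, $Q$ therefore meets each port of $Y$ in at most one arc.

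\textbf{Step 3}: Absorbing the pieces.

Let $Y_0\subset Y$ be a finite connected union of balls that meets $Q$, and put $Q_0=Q\cap Y_0$. The inclusion $Q_0\subset Y_0$ is a homotopy equivalence. Apply Lemma~\ref{lem:cap} to each port in the interior of $Y_0$, taking $a$ to be the arc in $Q$ if there is one. This embeds $Y_0$ in a contact handlebody $Y_0^+$ that still has $Q_0$ in its boundary. Without its half-disks, $Q_0$ is a deformation retract of the positive or negative part of $\partial Y_0^+$. So $Y_0^+$ has the dividing set of an invariant collar $Q_0\times I$, and by (F1) it is such a collar. An invariant collar can be compressed by a contact isotopy into any neighborhood of one of its ends. Hence $Y_0$ can be pushed into the parent piece, by a contact embedding that is the identity away from the attaching surface.

Only finitely many pieces are needed to join $C$ to the root. Working from the leaves of this subtree toward the root, choose each $Y_0$ large enough to receive the part of $C$ in $Y$, including what has been pushed in from its children, and push it into its parent. In the end $C$ lies in a compact part of the root. This part consists of $H$ and tight balls attached along thin disks, and these balls can be pushed into $H$ as well. All of these embeddings can be chosen to be the identity on $C_0$.
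\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closed}]
Take the fence $G$ from a contact cell decomposition in which each $3$-cell has at least two faces, and keep the notation above. Every dividing curve of $\partial E$ then follows a reduced loop in the dual graph of $E$. This loop crosses a thin disk coming from a $2$-cell, so it is not homotopic into $H$.

\textbf{Step 1}: The manifold $M$.

Let $N_0$ be the exterior of a small neighborhood of $B$ with pre-Lagrangian boundary. It is irreducible and has incompressible boundary. Splice an exterior of the maximal transverse right-handed trefoil to each boundary torus, inserting a rotative layer $T^2\times I$ to match the characteristic foliations. The result is an irreducible integer homology sphere $M$ with a contact structure $\xi$.

In an irreducible manifold, universal tightness is preserved by gluing along an incompressible convex surface with nonempty Legendrian boundary and boundary-parallel dividing arcs, and by gluing along an incompressible pre-Lagrangian torus~\cite{Col99,HKM02}. The manifold $E$ is universally tight by Lemma~\ref{lem:cap}, and the trefoil exterior cut along its fiber is a contact handlebody. So $\xi$ is universally tight.

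Let $\widehat M\supset\widehat N_0\supset H$ be the covers with fundamental group $\pi_1(H)$.

\textbf{Step 2}: All boundary components of $\widehat N_0$ are planes.

Loops in $\widehat N_0$ have intersection number zero with $S$. So otherwise some piece $Y$ contains a closed lift $\gamma$ of a power of a dividing curve. Suppose that $Y$ is not the root. The reduced loop of $\gamma$ lies in the dual graph of $Q$, so $\gamma$ crosses a thin disk that meets $Q$. A thin disk meets each of $R_\pm$ in a single arc. Hence $\gamma$ is a boundary component of $Q$, and it gives a closed dividing curve in the parent. By induction we may assume that $Y$ is the root. There every reduced loop lies in the dual graph of $H$, which is a contradiction.

\textbf{Step 3}: The conclusion of Lemma~\ref{lem:cover} holds for $\widehat M$.

By Step 2, $\widehat M$ is obtained from $\widehat N_0$ by attaching half-spaces $\R^2\times[0,\infty)$. These lift to the universal cover, so they are tight. Take a pre-Lagrangian plane just inside a boundary component of $\widehat N_0$. Near it we can write
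\[
\xi=\ker(\cos z\,dx-\sin z\,dy)=\ker(du-p\,dz),\qquad u=x\cos z-y\sin z,\quad p=-x\sin z-y\cos z .
\]
Every graph over the $(u,p)$-plane is convex with dividing line $p=0$. The boundary of the rectangle $|u|\le r$, $|p|\le r^2$ lifts to a Legendrian arc along which $z$ changes by $4/r$. A small perturbation near $p=0$ closes it up. For large $r$, we obtain a thin disk $\Delta$ that is as wide as we like and as close to the plane as we like.

The part of a given compact set beyond $\Delta$ lies in a ball bounded by $\Delta$ and a second convex disk with the same boundary. This ball is tight and both disks are thin. By (F1) it is an invariant collar of $\Delta$, so it can be compressed into $\widehat N_0$. We do this for the finitely many half-spaces that meet the compact set, and then apply Lemma~\ref{lem:cover}.

\textbf{Step 4}: Lifting isotopies.

Let $T_0,T_1\subset H$ be homotopic to $L$. A transverse isotopy from $T_0$ to $T_1$ in $M$ lifts to an isotopy in $\widehat M$ from $T_0$ to some lift of $T_1$. If that lift is the one in $H$, Step 3 moves the isotopy into $H$, and we are done.

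Otherwise the lift is separated from $H$ by a plane, a thin disk, or a lift of $S$ on the boundary of the root. Since $L$ is essential, it is then homotopic in $E$ to a curve in $R_\pm$. The reduced loop of $L$ crosses only the meridian disk of the sensor, and does so once. By the immersion property, both feet of the sensor handle are adjacent to one region of the merged ball. The four regions of the sensor ball lie in distinct regions of the merged ball, as they are separated by three of the six parallel arcs of a ring of two ports. So the sensor has a longitude that misses both its port and its dividing set. This is impossible, because $V$ and $V'$ have different dividing slopes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Extend the $\phi_s$ to $M$ by the identity and put $L_w=\phi_w(L)$. The equivalence of (a), (b) and (c) follows from Propositions~\ref{prop:handlebody} and~\ref{prop:closed}. The $\phi_s$ are smoothly trivial, as is every diffeomorphism of a handlebody rel boundary.

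It remains to compute a front of $L_w$. Draw in the surgery diagram a Legendrian spine $\Theta$ of a page of an open book supporting $\xi$~\cite{Gir02}. Every Legendrian graph can be isotoped into a standard neighborhood of $\Theta$. There it is described by finite data: the front of a tangle at each vertex of $\Theta$, with parallel strands along the edges. Fix such data for $L$ and for each graph $\phi_s^{\pm1}(\Theta)$. If a knot $J$ is given in this way, then $\phi_s^{\pm1}(J)$ is isotopic to the Legendrian satellite of $\phi_s^{\pm1}(\Theta)$ with pattern $J$. Its data are obtained by substitution. Iterating, and finally substituting into the front of $\Theta$, gives a front of $L_w$.

The first assertion follows by taking $\Pi$ with unsolvable word problem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:invariants}]
We use recursively inseparable sets, following an idea of Miller~\cite{Mil}. Let $I_0,I_1\subset\mathbb N$ be disjoint recursively enumerable sets such that no recursive set contains $I_0$ and misses $I_1$. Consider the group with generators $g,g_0,g_1,\dots$ and relations $g_n=1$ for $n\in I_0$ and $g_n=g$ for $n\in I_1$. In this group $g\ne1$. By Higman's theorem~\cite{Hig}, it embeds in a finitely presented group $\Pi$ in which words for the $g_n$ can be computed.

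The knots $L=L_1$ and $L_g$ of Theorem~\ref{thm:main} are not isotopic. For a computable invariant $f$, the set of $n$ with $f(L_{g_n})=f(L)$ is recursive and contains $I_0$. So it meets $I_1$, and $f(L_g)=f(L)$. The same argument applies to the push-offs.
\end{proof}

\section{Hardness in the 3-sphere}

\begin{proof}[Proof of Theorem~\ref{thm:pspace}]
Hearn--Demaine~\cite{HD} proved that the following problem is PSPACE-complete. Given a constraint graph with only OR and AND vertices of degree $3$, and two legal states $\rho_0,\rho_1$, can one pass from $\rho_0$ to $\rho_1$ through legal states by moving one token at a time? We reduce this problem to both isotopy problems.

\textbf{Step 1}: Adding sensors.

Let $e$ be an edge with ends $p,q$, where $q$ holds the token in $\rho_1$. Subdivide $e$ by an AND vertex whose main edge goes to $p$, and attach a sensor to it. Do this for every edge. A legal state of the old graph gives a legal state of the new one, in which all sensors are off and each old vertex holds the same tokens as before. Let $\sigma_i$ be the state given by $\rho_i$. Every old move is realized by two new moves, with the sensors off.

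Conversely, a legal state of the new graph gives a legal state of the old one: assign the token of $e$ to $p$ if $p$ holds its token, and to $q$ otherwise. A new move gives an old move or no change. If all sensors are on, the resulting state is $\rho_1$. Note also that all sensors can be switched on starting from $\sigma_1$.

\textbf{Step 2}: The links.

Let $H\subset H^+$ be the handlebodies of the new graph, with $H^+$ slightly thickened. Then $H^+$ is a standard neighborhood of a trivalent ribbon graph $\Lambda$ that does not depend on the state. Let $\Lambda'$ be the Legendrian grid graph in $S^3$ whose ribbon is the fiber surface of a positive torus link~\cite{Rud,BI}. It consists of horizontal and vertical lines, joined at each crossing, and its exterior is a contact handlebody. We embed $\Lambda$ in such a grid with linearly many lines. Each vertex and each edge gets a horizontal line, and each half-edge gets a vertical line, placed so as to give the required cyclic orders.

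Cut the neighborhood of $\Lambda'$ along thin disks into balls around its vertices, called \emph{tiles}. Up to contactomorphism, a tile together with its part of $(H,\xi_{\sigma_i})$ belongs to a finite list that does not depend on the input. The part of a tile outside $H$ does not depend on $i$. Choose contact cell decompositions of these outside parts once and for all, first on the thin disks and then on the tiles. The union $G$ of their $1$-skeleta is a fence.

Choose a Legendrian approximation of the boundary $B$ of its ribbon, using fixed local patterns at the vertices of $G$. Let $\mathcal L_i$ be the union of this approximation and the Legendrian cores of all sensors in $(H,\xi_{\sigma_i})$. It is a link in $(S^3,\xi_{st})$. Its front is obtained from the front of $\Lambda'$ by inserting tangles from a fixed finite list at the vertices and boundedly many parallel strands along the edges. So it can be drawn in polynomial time.

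\textbf{Step 3}: The reduction is correct.

Suppose that $\rho_0$ and $\rho_1$ are connected. Then $\sigma_0$ and $\sigma_1$ are connected with all sensors off. By Lemma~\ref{lem:states}(b) and (F1), there is a contactomorphism $(H,\xi_{\sigma_0})\to(H,\xi_{\sigma_1})$ rel boundary that preserves the cores of the sensors. It extends to a contactomorphism of $(S^3,\xi_{st})$ taking $\mathcal L_0$ to $\mathcal L_1$. Since the contactomorphism group of $(S^3,\xi_{st})$ is connected~\cite{Eli92}, the two links are Legendrian isotopic, and their push-offs are transversely isotopic.

Conversely, suppose that the push-offs $B\cup T_0$ and $B\cup T_1$ are transversely isotopic. All sensors can be switched on starting from $\sigma_1$. So there is a smooth isotopy in $S^3\setminus B$ from $T_1$ to a transverse link in which the self-linking number of every component is larger by $2$. The same is then true of $T_0$.

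Lift this isotopy of $T_0$ to $\widehat W$ and move it into $(H,\xi_{\sigma_0})$ by Lemma~\ref{lem:cover}. The change of self-linking number depends only on the contact structure along the isotopy, so it is preserved. We obtain a transverse link $T'\subset H$, smoothly isotopic to $T_0$, in which every self-linking number is larger by $2$. Carry the original disk system along this isotopy and make it convex in the complement of $T'$. By Lemma~\ref{lem:states}(c), all sensors are on in the resulting state. By Lemma~\ref{lem:states}(a), this state is connected to $\sigma_0$. By Step 1, $\rho_1$ is connected to $\rho_0$.
\end{proof}

\end{document}
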